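# Monodromy Maps Under Arbitrary Confluence of Painlevé and Garnier Systems and Applications to Large-Parameter Asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Painlevé equations degenerate into one another according to a coalescence diagram with ten vertices and fourteen arrows. We determine what these degenerations do to individual solutions. For traceless $2\times2$ rational linear systems with any number of poles, we prove that solutions of the inverse monodromy problem converge under a confluence if and only if an explicit part of their monodromy data converges, and that the two errors are comparable. Poles may merge in any pattern and at any rates, the limit may be ramified, and the monodromy need not be generic. It follows that, along every path in the diagram, the solutions of the degenerate equation are scaling limits of Bäcklund iterates of solutions of the more general one, with a unique seed identified by its monodromy. In particular, the transcendents of Painlevé I–V all arise in this way from Painlevé-VI, and the same holds for the degenerations of the Garnier systems. As an application, we prove the conjecture of Bothner, Miller, and Sheng that the rational solutions of Painlevé-III converge, at the corners of their pole region, to tritronquée solutions of Painlevé-II.

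## 1 Introduction

Every Painlevé equation other than the sixth can be derived from a more general one by letting parameters diverge. This procedure, called confluence or coalescence, acts on equations. It does not say which solutions have a limit, or which solution that limit is. We answer both questions for the whole coalescence diagram, and for Garnier systems in any number of variables.

### 1.1 Bäcklund transformations and coalescence

For $n\in\mathbb Z$ and $m\in\mathbb C$, the Painlevé-III equation
$$u''=\frac{(u')^2}{u}-\frac{u'}{x}+\frac{4(n+m)u^2+4(n-m)}{x}+4u^3-\frac4u \tag{1.1}$$
has a unique rational solution $u_n(x;m)$ that tends to $1$ at infinity. It is the $n$th Bäcklund iterate of $u_0\equiv1$. For large $n$ its poles accumulate in an eye-shaped region with corners at $\pm \mathrm in/2$ [3]. Bothner, Miller, and Sheng [4] conjectured limits for $u_n$ near the origin and near the corners. The first conjecture was proved by Barhoumi, Lisovyy, Miller, and Prokhorov [2]. They also showed that the Bäcklund iterates of a generic solution of Painlevé-III$(D_6)$ converge to a solution of Painlevé-III$(D_8)$, and computed the resulting map of monodromy manifolds.

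These limits correspond to two paths in a larger diagram [19, 21]. Its vertices are listed below by the pole orders of the quadratic differential attached to the linear system.

| VI | V | deg V | IV | P34 | III$(D_6)$ | III$(D_7)$ | III$(D_8)$ | II | I |
|---|---|---|---|---|---|---|---|---|---|
| 2,2,2,2 | 2,2,4 | 2,2,3 | 2,6 | 2,5 | 4,4 | 3,4 | 3,3 | 8 | 7 |

Each of the fourteen arrows either merges two poles, not both of odd order, or lowers an even order $k\ge4$ to $k-1$.

### 1.2 Results

Our first result settles the corner conjecture [4, Conjecture 4]. Let $W^\pm(\xi;m)$ be the increasing tritronquée solutions of
$$W''=2W^3+\xi W+m, \tag{1.2}$$
determined by $W^\pm\sim\pm \mathrm i(\xi/2)^{1/2}$ as $\xi\to\infty$ with $|\arg\xi|<2\pi/3$. In the convention of [18] their parameter is $\alpha=-m$.

**Theorem 1.1.** *For every $m\in\mathbb C$, as $n\to+\infty$,*
$$\left(\tfrac n4\right)^{1/3}\Big[1\pm \mathrm i\,u_n\Big(\pm \mathrm i\big(\tfrac n2+(\tfrac n{32})^{1/3}\xi\big);m\Big)\Big]=W^\pm(\xi;m)+\mathcal O(n^{-1/3}),$$
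*uniformly on compact sets that contain no pole of $W^\pm$.*

This is a special case of a general theorem, for which we need some notation. Fix $N\ge3$ and consider
$$\frac{\mathrm d\mathbf\Psi}{\mathrm d\lambda}=\frac{\mathbf A(\lambda)}{D(\lambda)}\mathbf\Psi,\qquad \mathbf\Psi(\infty)=\mathbb I. \tag{1.3}$$
Here $D$ is monic of degree $N$, and $\mathbf A$ is a traceless $2\times2$ polynomial matrix of degree at most $N-2$ that is nonzero at the roots of $D$. We call $\mathbf A$ *abelian* if it is a scalar polynomial times a constant matrix.

A *formal datum* $b$ consists of:

- the polynomial $D$;
- a polynomial $P$ of degree at most $2N$ that vanishes at most to first order at each multiple root of $D$;
- at each simple root $a$ of $D$, a square root $\theta_a$ of $P(a)/D'(a)^2$ with $2\theta_a\notin\{-1,-2,\dots\}$.

The system (1.3) *has formal datum $b$* if $-\det\mathbf A\equiv P \pmod D$. Put
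$$\omega=\frac{\sqrt P}{D}\,\mathrm d\lambda .$$
A root $a$ of $D$ of multiplicity $d$ is an *odd* pole, of order $k=2d-1$, if $d\ge2$ and $P(a)=0$. Otherwise it is an *even* pole, of order $k=2d$, and the residue $\theta_a$ of $\omega$ is its *exponent*. Poles of order $2$ are *Fuchsian*. The list of orders is the *type* of $b$. Isomonodromic deformations of (1.3) give the ten Painlevé systems when $N=4$, and the Garnier systems and their degenerations when $N>4$.

The *monodromy datum* of (1.3) consists of its monodromy representation and its lines of subdominant solutions. There is one line at each Fuchsian pole and there are $k-2$ at a pole of order $k\geq3$; see Section 2.

Let $b_\nu$ be a sequence of formal data, and let $b$ be one for which $D$ has a multiple root. Let $\epsilon_\nu$ be the sum of $\|D_\nu-D\|$, $\|P_\nu-P\|$ and the distances between corresponding exponents at the simple roots of $D$. We write $b_\nu\to b$ if $\epsilon_\nu\to0$. The poles of $b_\nu$ that tend to a given multiple root of $D$ form a *cluster*.

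**Definition 1.2.** Let $|\phi|<\pi/2$. The sequence is *admissible*, with phase $\phi$, if the following holds. Whenever $\sigma_\nu$ is a sum of exponents of one cluster with coefficients $0,\pm1$, and $\operatorname{Re}(\mathrm e^{-\mathrm i\phi}\sigma_\nu)$ is bounded along a subsequence, $\sigma_\nu$ is bounded along that subsequence. At Fuchsian poles in clusters we then choose the signs of the exponents so that $\operatorname{Re}(\mathrm e^{-\mathrm i\phi}\theta_a)\ge0$.

This is no restriction, because *every sequence $b_\nu\to b$ splits into finitely many admissible ones.* Indeed, for each $\nu$ there are at most $M=N3^N$ sums $\sigma$. Fix $M+1$ distinct phases. For small $c>0$, each $\sigma$ satisfies $|\operatorname{Re}(\mathrm e^{-\mathrm i\phi}\sigma)|<c|\sigma|$ for at most one of them, so some phase avoids this for all $\sigma$. If the exponents have bounded imaginary parts, the sequence is admissible with $\phi=0$.

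We now describe the *confluence map* $\kappa_\nu$. Surround each pole of $b$ by a small disc. On the boundary of the disc about a pole of order $k\ge3$, mark one point in each of its $k-2$ sectors. For large $\nu$, the curves $\omega_\nu(\dot\gamma)=\mathrm e^{\mathrm i\phi}$ that enter the disc at these points end at poles of the cluster (Lemma 3.1). Given a monodromy datum $\mathsf X$ for $b_\nu$, keep the monodromy outside the discs and the lines at the Fuchsian poles of $b$. Carry to each marked point the line found at the end of its curve. The result $\kappa_\nu(\mathsf X)$ is a point of a manifold $\mathcal R$ that contains the monodromy data for $b$. The map $\kappa_\nu$ depends only on the ends and homotopy classes of the curves.

**Theorem 1.3.** *Let $b_\nu\to b$ be admissible. Let $\mathbf A$ be a non-abelian system with formal datum $b$ and monodromy datum $\mathsf Y$, and let $\mathsf X_\nu$ be monodromy data for $b_\nu$. The following are equivalent.*

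1. *For all large $\nu$ there is a system $\mathbf A_\nu$ with formal datum $b_\nu$ and monodromy datum $\mathsf X_\nu$, and $\mathbf A_\nu\to\mathbf A$.*
2. *$\kappa_\nu(\mathsf X_\nu)\to\mathsf Y$.*

*When they hold, then for large $\nu$*
$$\|\mathbf A_\nu-\mathbf A\|+\epsilon_\nu\ \asymp\ \operatorname{dist}\big(\kappa_\nu(\mathsf X_\nu),\mathsf Y\big)+\epsilon_\nu. \tag{1.4}$$

Solvability of the inverse problem for $b_\nu$ is part of the conclusion. Resonant exponents and reducible monodromy are allowed.

To pass to Bäcklund iterates, let $z$ range over a closed polydisc $Z$. Let $b(z)$ be a holomorphic family of formal data with constant type and exponents. A *Bäcklund family* over it is a family $b_\nu(z)$, defined for large real $\nu$, with these properties:

- it is continuous, holomorphic in $z$, and of constant type;
- it converges to $b(z)$ uniformly, with error at most $\epsilon_\nu\to0$;
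- its exponents are $\theta_a+\nu v_a$, with constants $\theta_a\in\mathbb C$ and $v_a\in\mathbb Z$.

We use the phase $\phi=0$. Continuation in $(\nu,z)$ identifies the monodromy data for all the $b_n(z)$ with $n$ an integer. Write $\mathbf A_n(z;\mathsf X)$ for the system with data $b_n(z)$ and $\mathsf X$, when it exists. For fixed $n$ this is an isomonodromic family, and $n\mapsto n+1$ is a Schlesinger transformation [13]. These systems are therefore the Bäcklund iterates of one solution.

**Theorem 1.4.** *For a Bäcklund family and large $n$, the confluence map $\kappa$ is independent of $n$ and $z$. Moreover:*

**(a)** *Suppose $\mathsf Y$ is the monodromy datum of a non-abelian system $\mathbf A(z)$ with formal datum $b(z)$, for all $z$ in a nonempty compact set $K\subset Z$. Then there is exactly one $\mathsf X$ with $\kappa(\mathsf X)=\mathsf Y$. For large $n$ the iterates exist on $K$, and uniformly there*
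$$\mathbf A_n(z;\mathsf X)=\mathbf A(z)+\mathcal O(\epsilon_n).$$

**(b)** *If a subsequence of $\mathbf A_n(z;\mathsf X)$ converges to a system with formal datum $b(z)$, that system has monodromy datum $\kappa(\mathsf X)$. If two consecutive lines of $\kappa(\mathsf X)$ coincide, there is no such subsequence, even after constant gauge transformations.*

**(c)** *Split each pole of $b(z)$ in any way into new poles of the same total multiplicity, with no odd pole arising from an even one and at most one from an odd one. Then there is a Bäcklund family of the resulting type, with $\epsilon_n=\mathcal O(n^{-2/(k-2)})$, where $k$ is the largest order of a pole that changes.*

For $N=4$, let $\mathbf v$ be an eigenvector of $\mathbf A(a)$ at a pole $a$. The polynomial $\mathbf v\wedge\mathbf A(\lambda)\mathbf v$ has degree at most two and vanishes at $a$. If it is not identically zero, its other zero $q\in\mathbb P^1$ is the apparent singularity of the associated scalar equation. After a Möbius normalization of the poles, $q$ is the Painlevé function [13, 19, 21].

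**Corollary 1.5.** *Let $J'$ lie below $J$ in the coalescence diagram, at any distance. Let $q(z)$ be the Painlevé function of an isomonodromic family of type $J'$. Then $q(z)$ is the limit of rescaled Bäcklund iterates of a single solution of type $J$, uniformly on compact subsets of $Z$ where the family and $q$ are defined. In particular, one may always take $J=\mathrm{VI}$.*

For the fourteen arrows, $\kappa$ is one of two operations (Remark 3.3). Merging two poles cuts the surface along one arc between them. Lowering an order forgets one line. For example, II $\to$ I forgets one of six lines, and the exceptional solutions in (b) are those for which one particular Stokes multiplier vanishes.

The direct problem under confluence has a long history; see Glutsyuk [9] and Hurtubise, Lambert, and Rousseau [12]. The closest work to ours is that of Klimeš [17]. For general confluent families of $\mathfrak{sl}_2$-connections he uses the trajectories of rotated quadratic differentials to define a confluent monodromy whose outer part converges. He shows that it classifies the family, that it is constant under isomonodromy, and that its character variety is birational to the usual one. Thus the implication $1\Rightarrow2$, without a rate, and the generic injectivity of $\kappa_\nu$ are essentially known, and we take the use of trajectories from these works. We prove what we need because we require estimates along arbitrary sequences and injectivity at every transversal point. The two topological operations appear in Chekhov, Mazzocco, and Rubtsov [6]. Birational maps of character varieties are constructed by Paul and Ramis [20] and by Hiroe and Yamakawa [10].

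Our main contribution is the implication $2\Rightarrow1$, which starts from monodromy data and produces convergent solutions, together with (1.4) and Theorem 1.4. To our knowledge, results of this kind were available only for particular degenerations, each treated separately. These include VI $\to$ V [15, 16], V $\to$ III$(D_6)$ [11], II $\to$ I [5, 14], and III$(D_6)\to$ III$(D_8)$ [2].

### 1.3 Overview of the paper

Section 2 describes the monodromy data and gives local coordinates on $\mathcal R$. Section 3 constructs the trajectories. Section 4 shows that the confluence map loses no information. We prove Theorem 1.3 in Section 5, Theorem 1.4 and Corollary 1.5 in Section 6, and Theorem 1.1 in Section 7.

## 2 General monodromy data

### 2.1 Subdominant solutions

We recall some standard facts [8, 21, 22]. At a pole $a$ of order $k\ge3$ there are $k-2$ *Stokes rays*, the directions in which the leading term of $\int\omega$ is imaginary. They bound $k-2$ sectors. In each sector exactly one line of solutions tends to zero, and adjacent sectors have distinct lines. These *subdominant* solutions have the form
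$$(\mathbf v+o(1))\,\mathrm e^{\pm\int\omega}\quad(a\text{ even}),\qquad \mathcal O(|\lambda-a|^{-1/4})\,\mathrm e^{\pm\int\omega}\quad(a\text{ odd}),$$
where $\mathbf v$ is an eigenvector of $\mathbf A(a)$. The estimates persist in the interiors of the two neighboring sectors.

At a Fuchsian pole, exactly one line of solutions has the form $(\lambda-a)^{\theta_a}$ times a holomorphic nonvanishing vector. All these lines depend holomorphically on parameters, including $\theta_a$, in families of constant type. We call the sectors and the Fuchsian poles the *ends*.

The following is a version of the framed local systems of [1, 7].

**Definition 2.1.** A *monodromy datum* for $b$ is a rank two local system on the complement of the poles, with a flat area form $\wedge$ and a trivialization at $\infty$, together with a flat line at each end. The lines of adjacent sectors must be distinct, and the formal monodromy at each even pole $a$ must be $\mathrm e^{2\pi \mathrm i\theta_a}$.

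At a Fuchsian pole the line is invariant, and the formal monodromy is the eigenvalue on it. At any other even pole, mark a sector $+$ if $\mathrm e^{\int\omega}$ is small there, and $-$ otherwise. The marks alternate. Move a vector from one line to the next by the rule
$$e_+\wedge e_-=1. \tag{2.1}$$
One counterclockwise turn multiplies a vector in a $+$ line by a number, which is the formal monodromy. By the asymptotics above, every system determines a monodromy datum.

**Lemma 2.2.** *A system is determined by its formal and monodromy data.*

*Proof.* Given two systems with the same data, $\mathbf G=\widetilde{\mathbf\Psi}\mathbf\Psi^{-1}$ is single-valued and preserves all the lines. Near an irregular pole, use the subdominant solutions of two adjacent sectors as a basis. The exponentials cancel, and $\mathbf G=\mathcal O(|\lambda-a|^{-1/2})$ in every direction.

At a Fuchsian pole with $2\theta_a\notin\mathbb Z$, $\mathbf G$ preserves both eigenlines and is bounded. If $2\theta_a\in\mathbb Z_{\ge0}$, complete the subdominant solution to a basis. The second solution is $\mathcal O(|\lambda-a|^{-\theta_a}|\log|\lambda-a||)$, so $\mathbf G$ grows at most logarithmically.

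All singularities are therefore removable, and $\mathbf G\equiv\mathbb I$. ∎

### 2.2 Monodromy manifold

Fix $b$, the discs about its poles, and the marked points $p_j$. An *outer datum* consists of an $\mathrm{SL}_2$ local system outside the discs, trivialized at $\infty$, a line at each $p_j$, and an invariant line along each circle about a Fuchsian pole. It is *transversal* if the lines at consecutive marked points are distinct when compared along the arc between them. In that case (2.1) defines its formal monodromy around each even pole. Monodromy data for $b$ are the transversal outer data with the prescribed formal monodromies.

The outer data form a complex manifold $\mathcal R$. A Fuchsian pole contributes the three-dimensional manifold of pairs consisting of a matrix and an invariant line. A pole of order $k\ge3$ contributes $\mathrm{SL}_2\times(\mathbb P^1)^{k-2}$. The relation in the fundamental group eliminates the matrix of one irregular pole. If $e$ is the number of even poles, then
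$$\dim\mathcal R=\sum_a(k_a+1)-3=2N-3+e.$$
The distance in (1.4) refers to any Riemannian metric on $\mathcal R$.

For small $\tau\in\mathbb C^e$, let $b(\tau)$ be obtained by adding $\tau_a\,\mathrm d\lambda/(\lambda-a)$ to the polar part of $\omega$ at each even pole $a$.

**Lemma 2.3.** *Let $\mathbf A$ be non-abelian, with data $b$ and $\mathsf Y$. There is a holomorphic family of systems $\mathbf A(s,b')$ with formal data $b'$, defined for $s$ near $0\in\mathbb C^{2N-3}$ and $b'$ near $b$, with $\mathbf A(0,b)=\mathbf A$ and the following property. The map $F$ that sends $(s,\tau)$ to the monodromy datum of $\mathbf A(s,b(\tau))$ is biholomorphic onto a neighborhood of $\mathsf Y$ in $\mathcal R$.*

*Proof.* The differential of $\mathbf A\mapsto-\det\mathbf A \bmod D$ is $\mathbf B\mapsto\operatorname{Tr}(\mathbf A\mathbf B)\bmod D$. Suppose it is not onto. Then some $f\not\equiv0\pmod D$ satisfies
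$$\sum\operatorname{res}\frac{f\operatorname{Tr}(\mathbf A\mathbf B)}{D}=0\qquad\text{for all traceless }\mathbf B\text{ with }\deg\mathbf B\le N-2,$$
the sum being over the roots of $D$. This says that the remainder $\mathbf C$ of $f\mathbf A$ modulo $D$ is constant. It is nonzero, because $\mathbf A$ does not vanish at the roots of $D$. The commutator $[\mathbf C,\mathbf A]$ is divisible by $D$ and has smaller degree, so it vanishes. Then $\mathbf A$ is abelian, a contradiction.

The implicit function theorem now gives a family $\mathbf A(s,b')$ that is injective in $s\in\mathbb C^{3(N-1)-N}$. The formal monodromies of $F(s,\tau)$ determine $\tau$, and then Lemma 2.2 determines $s$. Thus $F$ is an injective holomorphic map between manifolds of equal dimension, and so it is biholomorphic onto an open set. ∎

## 3 Trajectories in a cluster

Fix an admissible sequence $b_\nu\to b$ and a pole of $b$ of multiplicity $d\ge2$ and order $k$. Place this pole at $0$, and let $B=\{|\lambda|<r\}$ be its disc.

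### 3.1 Landing of the trajectories

A *trajectory* is a solution of $\omega_\nu(\dot\gamma)=\mathrm e^{\mathrm i\phi}$, where the branch of $\omega_\nu$ is continued along $\gamma$. For the leading term $C\lambda^{-k/2}\mathrm d\lambda$ of $\omega$, each sector contains one radial trajectory running into $0$. We put the marked points $p_j\in\partial B$ on these rays.

If $r$ is small, the trajectory $\gamma_j$ of $\omega$ that enters $B$ at $p_j$ stays in its sector. Its modulus has negative derivative, and $|\gamma_j(t)|\asymp(1+t)^{-2/(k-2)}$. Let $\gamma_{j,\nu}$ be the corresponding trajectory of $\omega_\nu$, and put
$$E_\nu=|D_\nu|\,|P_\nu|^{-3/2}.$$

**Lemma 3.1.** *For large $\nu$, each $\gamma_{j,\nu}(t)$ lies in $B$ for all $t>0$ and converges to an end of $b_\nu$. For any system with formal datum $b_\nu$, the solutions in the line of that end tend to zero along $\gamma_{j,\nu}$. For every $\delta>0$ there is $t_0$ such that, for all large $\nu$,*
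$$|\lambda|+E_\nu(\lambda)\le\delta\qquad\text{on }\gamma_{j,\nu}([t_0,\infty)).$$

*Proof.* Fix $r'\le r$ and $\delta'>0$. In Step 1 the constants $C$ do not depend on $r'$, $\delta'$ or large $\nu$.

*Step 1: a domain.* We construct $\Omega_\nu$, equal to $\{|\lambda|<r'\}$ with at most one small disc removed, such that
$$E_\nu\le C(\delta'+r'^{1/2})\ \text{ on }\Omega_\nu,\qquad \int_{\partial\Omega_\nu}|\omega_\nu|=\mathcal O(1)\ \text{ as }\nu\to\infty. \tag{3.1}$$
If the limiting pole is even, nothing needs to be removed.

If it is odd, $P_\nu$ has a single zero $c_\nu\to0$ in $B$. Let $\rho_1\le\dots\le\rho_d$ be the distances from $c_\nu$ to the roots $a_i$ of $D_\nu$ in $B$. With $\rho=|\lambda-c_\nu|$ we have $E_\nu\le Cf(\rho)$, where
$$f(\rho)=\rho^{-3/2}\prod_{i=1}^d\max(\rho,\rho_i).$$
For $\rho\ge\rho_2$ we have $f(\rho)\le C\rho^{1/2}$. So if $\rho_2=0$, we again remove nothing.

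If $\rho_2>0$, then $f$ decreases on $(0,\rho_2]$ from $\infty$ to $f(\rho_2)=o(1)$. Define $\rho_*$ by $f(\rho_*)=\delta'$. Since $f(\rho/K)\le K^{3/2}f(\rho)$ for $K\ge1$, we have $\rho_*/\rho_2\to0$. Choose $R\in\{\rho_*,4\rho_*\}$ so that $\rho_1\notin(R/2,2R)$, and remove the disc $\rho\le R$. On its boundary $|\lambda-a_i|\ge\frac12\max(R,\rho_i)$ for every $i$. The $|\omega_\nu|$-length of that circle is therefore at most $C/f(R)\le8C/\delta'$. This proves (3.1).

*Step 2: periods.* In the even case $\omega_\nu$ is single-valued on $B$. In the odd case it is single-valued on the double cover $\mu^2=\lambda-c_\nu$, which is again a disc, and it changes sign under $\mu\mapsto-\mu$. In either disc, the integral of $\omega_\nu$ over a Jordan curve is $2\pi \mathrm i\sigma$, with $\sigma$ one of the sums in Definition 1.2.

*Step 3: no exit.* We have $\gamma_{j,\nu}\to\gamma_j$ on bounded time intervals. Hence $\gamma_{j,\nu}$ enters $\Omega_\nu$ at a bounded time. Suppose that, along a subsequence, it returns to $\partial\Omega_\nu$ after a further time $T_\nu$. Then $T_\nu\to\infty$.

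If it returns to the outer circle, close it, or its lift, with a boundary arc. If it reaches the inner circle, join its two lifts by an arc of each boundary circle. In both cases we obtain a Jordan curve, and (3.1) gives
$$2\pi \mathrm i\sigma_\nu=\pm l\,\mathrm e^{\mathrm i\phi}T_\nu+\mathcal O(1),\qquad l\in\{1,2\}.$$
Thus $\sigma_\nu$ is unbounded while $\operatorname{Re}(\mathrm e^{-\mathrm i\phi}\sigma_\nu)$ is bounded, contrary to admissibility.

Taking $r'=r$ shows that the trajectory stays in $B$. Taking $r'$ and $\delta'$ small gives the last assertion of the lemma.

*Step 4: landing.* Fix $\nu$. In the disc of Step 2, the trajectory is an orbit of the vector field $\mathrm e^{\mathrm i\phi}/\omega_\nu$. This field is holomorphic near the closure of the orbit and vanishes only at poles. The orbit is not periodic, since it never returns to $\partial B$.

Suppose it accumulates at a point that is not a pole. Take a short segment through that point, orthogonal to the field. As in the Poincaré–Bendixson theorem, successive crossings of the segment move monotonically along it. Their signed distances $\ell_i$ in the metric $|\omega_\nu|$ are therefore nonzero and tend to zero. Two successive crossings give a Jordan curve with period $\mathrm e^{\mathrm i\phi}(T_i+\mathrm i\ell_i)$, where $T_i$ is real. This is impossible, because there are only finitely many such periods. So the limit set consists of poles and, being connected, is a single pole $a$.

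Along the trajectory, $\int\omega_\nu=\mathrm e^{\mathrm i\phi}t+\text{const}$ with $|\phi|<\pi/2$. If $a$ is irregular, the trajectory therefore approaches it inside a sector, and the subdominant solution decays.

If $a$ is Fuchsian, let $\varrho$ be the residue of the branch of $\omega_\nu$ along the trajectory. Convergence to $a$ forces $\operatorname{Re}(\mathrm e^{-\mathrm i\phi}\varrho)<0$, so $\theta_a=-\varrho$. Hence $|(\lambda-a)^{\theta_a}|\asymp \mathrm e^{-t\cos\phi}\to0$. ∎

### 3.2 The complementary regions

The $\gamma_{j,\nu}$ lie on leaves of a foliation and meet $\partial B$ only at their initial points, so they are pairwise disjoint. Their closures cut $B$ into simply connected *regions*. The boundary of a region consists of arcs of $\partial B$, trajectories, and *corners* at poles.

A corner that contains $\ell$ Stokes rays meets $\ell+1$ ends, counted with repetition; at a Fuchsian pole $\ell=0$. We regard a region as a polygon. Its *vertices* are the ends met by its corners. Its *sides* are its arcs of $\partial B$ and the Stokes rays in its corners.

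**Lemma 3.2.** *For large $\nu$, every region is one of the following:*

- *a bigon containing no zero of $P_\nu$ or $D_\nu$;*
- *a triangle containing the zero of $P_\nu$ and no pole;*
- *a monogon containing the zero of $P_\nu$ and one Fuchsian pole.*

*At most one region is not a bigon, and if there is one, the cluster has no odd pole. The graph $\mathcal T$ that joins each region to a pole by one edge for each corner is a tree.*

*Proof.* The count is Teichmüller's lemma [23]. Cut off the corners by small circular arcs, and follow the argument of $\omega_\nu(\text{tangent})$ around the boundary of a region. If the region contains $n_P$ zeros of $P_\nu$ and $n_D$ zeros of $D_\nu$, the total change is $\pi(2+n_P-2n_D)$.

The argument is constant along trajectories. Along an arc of $\partial B$, including the turns at its endpoints, the change is a multiple of $\pi$. It can therefore be computed from the leading term of $\omega$, which gives $\frac\pi2-\pi+\frac\pi2=0$. Similarly, a corner containing $\ell$ Stokes rays contributes $\frac\pi2+\ell\pi+\frac\pi2$. Hence
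$$\#\{\text{vertices}\}=2+n_P-2n_D .$$
The left side is positive, and $P_\nu$ has at most one zero in $B$. This gives the three cases. An odd pole is itself the zero of $P_\nu$ and cannot lie inside a region, which gives the second statement.

The graph $\mathcal T$ is connected, because the regions on the two sides of a trajectory have corners at its endpoint. A cycle in $\mathcal T$ would give a Jordan curve in $B$ that avoids the trajectories and has one of them on each side. The inner one could not reach $\partial B$. ∎

**Remark 3.3.** A bigon either has one corner, containing one Stokes ray, or has two corners, containing none. If two poles merge and their orders add, all regions are bigons and exactly one has two corners. Then $\kappa_\nu$ cuts the surface along the arc that this bigon defines. If a single even pole becomes odd, one region is a triangle with one corner, and $\kappa_\nu$ forgets the line at its middle vertex.

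## 4 Injectivity of the confluence map

**Proposition 4.1.** *Let $\nu$ be large, and let $\mathsf X$ be a monodromy datum for $b_\nu$ such that $\kappa_\nu(\mathsf X)$ is transversal.*

**(a)** *At an even pole of $b$ with disc $B$, the formal monodromy of $\kappa_\nu(\mathsf X)$ is $\exp\oint_{\partial B}\omega_\nu$.*

**(b)** *If $\widetilde{\mathsf X}$ is a monodromy datum for $b_\nu$ with $\kappa_\nu(\widetilde{\mathsf X})=\kappa_\nu(\mathsf X)$, then $\widetilde{\mathsf X}=\mathsf X$.*

*Proof.* Both statements are immediate at Fuchsian poles of $b$, so consider a cluster. By transversality and Definition 2.1, the two lines at the ends of any side of a region are distinct.

(a) Here all regions are bigons. Fix a branch of $\omega_\nu$ on $B$. Mark a trajectory, and its end, $+$ or $-$ according to whether $\exp\int\omega_\nu$ decays or grows along it. This agrees with the marks of Section 2.1.

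Form the graph whose vertices are the ends and whose edges are the bigons, and add a loop around each Fuchsian pole. Put the line $L$ at each $+$ vertex and its dual $L^*$ at each $-$ vertex. The rule (2.1) on the edges and the monodromy on the loops define a rank one local system on this graph. Its holonomy around a pole $a$ is $\exp(2\pi \mathrm i\operatorname{res}_a\omega_\nu)$.

The required formal monodromy is the holonomy of the walk obtained by following $\partial B$. This walk traverses each bigon with two corners twice, in opposite directions. What remains is one circuit around each pole. This proves (a).

(b) Let $G$ be the isomorphism of the two local systems outside the discs. It preserves $\wedge$ and the lines at the marked points. Continue it along $\gamma_{j,\nu}$ and restrict it to the line of the end. This gives an isomorphism $g_j$ between the lines of $\mathsf X$ and $\widetilde{\mathsf X}$ at that end.

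A *matching* at an irregular pole is a choice of isomorphism between the two lines in each sector, such that the two choices on either side of any Stokes ray together preserve $\wedge$. A matching at a Fuchsian pole is an isomorphism of the two invariant lines as local systems. At an even pole the formal monodromies of $\mathsf X$ and $\widetilde{\mathsf X}$ agree, so an isomorphism given at one place extends to a unique matching.

We claim that, at each pole reached by trajectories, all the $g_j$ belong to one matching. Choose the root of $\mathcal T$ to be the region that is not a bigon, if there is one. Otherwise choose the odd pole, if there is one, and otherwise any pole. All other regions are then bigons, and all other poles of $\mathcal T$ are even. We argue by induction from the leaves.

Consider a corner at a pole $a$ that belongs to a child region. Let $g,g'$ be the isomorphisms on its two trajectories.

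- If the bigon has one corner, its trajectories are joined by a single arc of $\partial B$. Then $g$ and $g'$ are restrictions of one continuation of $G$, so together they preserve $\wedge$ across the Stokes ray.
- If the bigon has two corners, then by induction the two isomorphisms at the far corner agree; call them $g''$. The pairs $(g,g'')$ and $(g',g'')$ both preserve the nonzero wedge product of the two lines of the bigon. Hence $g=g'$ across the corner.

So the matching relations hold at all child corners. If $a$ is the root, these are all the corners. Otherwise exactly one corner is omitted and $a$ is even, so the $g_j$ belong to the unique matching that extends any one of them. This proves the claim.

We now extend $G$ over each region. In a bigon or triangle, the matchings give an isomorphism at each vertex, and these preserve $\wedge$ along each side. They are restrictions of one linear map. For a triangle this follows from the identity
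$$(e_2\wedge e_3)e_1+(e_3\wedge e_1)e_2+(e_1\wedge e_2)e_3=0.$$
The linear map agrees with $G$ on each arc of the region, because it does so on two distinct lines.

In a monogon, let $M,\widetilde M$ be the monodromies around the inner pole, and let $e$ span the line at the vertex. The two lines on the arc are spanned by $e$ and $Me$, so these vectors form a basis. The matching gives $GMe=\widetilde MGe$. The exponents agree, so $\operatorname{Tr}M=\operatorname{Tr}\widetilde M$, and the Cayley–Hamilton theorem gives $GM=\widetilde MG$. As $M$ is not scalar, it has a unique eigenline with the prescribed eigenvalue, and $G$ preserves it.

These extensions agree across the trajectories, since both sides continue $G$ from $\partial B$. They preserve all the lines. Hence $\mathsf X=\widetilde{\mathsf X}$. ∎

## 5 The inverse problem and proof of Theorem 1.3

### 5.1 An estimate for the direct problem

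**Proposition 5.1.** *Let $\mathbf A$ be a system with formal datum $b$. There are a neighborhood $\mathcal U$ of $\mathbf A$ and a constant $C$ such that the following holds for large $\nu$. If $\mathbf A'\in\mathcal U$ has data $(b,\mathsf Y')$ and $\mathbf A''\in\mathcal U$ has data $(b_\nu,\mathsf X'')$, then*
$$\operatorname{dist}\big(\kappa_\nu(\mathsf X''),\mathsf Y'\big)\le C\epsilon,\qquad \epsilon:=\|\mathbf A''-\mathbf A'\|+\epsilon_\nu .$$

*Proof.* The monodromy outside the discs and the lines at the Fuchsian poles of $b$ depend holomorphically on the coefficients and exponents. It remains to estimate the line at a marked point $p_j$. We may assume that $\epsilon$ is small.

Place the pole at $0$. After a fixed constant conjugation, $A_{12}$ is bounded away from zero near $0$, for all matrices in $\mathcal U$. Take either of the two systems, drop its indices, and write $-\det\mathbf A=P+DQ$. For a solution $(\psi_1,\psi_2)^{\mathsf T}$ put
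$$\eta=\frac{A_{11}+A_{12}\psi_2/\psi_1}{\sqrt P}.$$
Along a trajectory, $\dot\lambda=\mathrm e^{\mathrm i\phi}D/\sqrt P$. A direct calculation gives
$$\frac{\dot\psi_1}{\psi_1}=\mathrm e^{\mathrm i\phi}\eta,\qquad \dot\eta=\mathrm e^{\mathrm i\phi}\big(1-\eta^2+r_0+r_1\eta\big), \tag{5.1}$$
where
$$r_0=\frac DP\Big(Q+\partial_\lambda A_{11}-A_{11}\frac{\partial_\lambda A_{12}}{A_{12}}\Big),\qquad r_1=\frac D{\sqrt P}\Big(\frac{\partial_\lambda A_{12}}{A_{12}}-\frac{\partial_\lambda P}{2P}\Big).$$
Both are $\mathcal O(|D||P|^{-3/2})$. Put $c=\frac12\cos\phi$. By Lemma 3.1 we can fix $t_0\ge1$ so that $|r_0|+2|r_1|\le c^2$ for $t\ge t_0$, both on $\gamma_j$ and on $\gamma_{j,\nu}$.

On the circle $|\eta+1|=c$, the equation (5.1) gives
$$\tfrac12\tfrac{\mathrm d}{\mathrm dt}|\eta+1|^2\ge4c^3-c^3-c^3>0.$$
The disc $|\eta+1|\le c$ is therefore invariant in backward time. Solving backward from $\eta(T)=-1$ and letting $T\to\infty$ along a subsequence, we obtain a solution that stays in this disc for all $t\ge t_0$.

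For this solution $\operatorname{Re}(\mathrm e^{\mathrm i\phi}\eta)\le-c$ and $\psi_2/\psi_1$ is bounded, so $(\psi_1,\psi_2)\to0$. The Wronskian is constant, so at most one line of solutions tends to zero. By Lemma 3.1, we have found the line of the end.

Let $\eta$ and $\eta_\nu$ be these solutions for $\mathbf A'$ along $\gamma_j$ and for $\mathbf A''$ along $\gamma_{j,\nu}$. Their difference $\Delta$ satisfies
$$\dot\Delta=\mathrm e^{\mathrm i\phi}(-\eta-\eta_\nu+r_1)\Delta+H,\qquad |H|\le2\sum_{i=0,1}\big|r_{i,\nu}(\gamma_{j,\nu}(t))-r_i(\gamma_j(t))\big|.$$
The coefficient of $\Delta$ has real part at least $4c-2c-c^2\ge c$. With $T=c^{-1}\log(1/\epsilon)$, this yields
$$|\Delta(t_0)|\le C\epsilon+C\int_{t_0}^T\mathrm e^{-ct}|H(t)|\,\mathrm dt. \tag{5.2}$$

It remains to bound $H$. For $t_0\le t\le T$, consider the disc $|\lambda-\gamma_j(t)|\le\frac12|\gamma_j(t)|$. There $|\lambda|\ge t^{-2}/C$, and $|P|\ge|\lambda|/C$ is much larger than $\epsilon$. Consequently the two vector fields differ by $\mathcal O(\epsilon t^6)$ there, and so do the two versions of each $r_i$. Also $\partial_\lambda r_i=\mathcal O(t^2)$.

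The derivative of the limiting field is $\mathcal O(|\lambda|^{1/2})$, which is at most $c/2$ if $t_0$ was chosen large enough. The two trajectories differ by $\mathcal O(\epsilon)$ at time $t_0$. Gronwall's inequality gives
$$|\gamma_{j,\nu}(t)-\gamma_j(t)|\le C\epsilon\,\mathrm e^{ct/2}$$
as long as $\gamma_{j,\nu}(t)$ stays in the disc. Since $\epsilon\,\mathrm e^{cT/2}=\epsilon^{1/2}\ll T^{-2}$, it stays there until time $T$.

Hence $|H|\le C\epsilon t^2\mathrm e^{ct/2}$, and (5.2) gives $\Delta(t_0)=\mathcal O(\epsilon)$. Transporting the two lines back over the fixed interval $[0,t_0]$ completes the proof. ∎

### 5.2 Proof of Theorem 1.3

If statement 1 holds, apply Proposition 5.1 with $\mathbf A'=\mathbf A$ and $\mathbf A''=\mathbf A_\nu$. This gives statement 2, and it bounds the right side of (1.4) by a multiple of the left.

Now assume statement 2. Use the family $\mathbf A(s,b')$ and the chart $F$ of Lemma 2.3, with $s$ in a small closed ball. Let $F_\nu(s)$ be the image under $\kappa_\nu$ of the monodromy datum of $\mathbf A(s,b_\nu)$. It is holomorphic in $s$. Proposition 5.1 gives, uniformly on the ball,
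$$\operatorname{dist}\big(F_\nu(s),F(s,0)\big)\le C\epsilon_\nu .$$

For large $\nu$, both $F_\nu(s)$ and $\kappa_\nu(\mathsf X_\nu)$ lie in the image of $F$, and so they are transversal. By Proposition 4.1(a) they have the same formal monodromies. Their coordinates $\tau$ are therefore equal:
$$F^{-1}(F_\nu(s))=(S_\nu(s),\tau_\nu),\qquad F^{-1}(\kappa_\nu(\mathsf X_\nu))=(s'_\nu,\tau_\nu). \tag{5.3}$$
Here $|S_\nu(s)-s|\le C\epsilon_\nu$ and $|s'_\nu|\le C\operatorname{dist}(\kappa_\nu(\mathsf X_\nu),\mathsf Y)$.

The map $s\mapsto s-S_\nu(s)+s'_\nu$ sends the ball into itself. By Brouwer's theorem it has a fixed point $s_\nu$. This point satisfies $S_\nu(s_\nu)=s'_\nu$ and $|s_\nu|\le|s'_\nu|+C\epsilon_\nu$.

By (5.3), $F_\nu(s_\nu)=\kappa_\nu(\mathsf X_\nu)$. Proposition 4.1(b) then shows that $\mathbf A_\nu:=\mathbf A(s_\nu,b_\nu)$ has monodromy datum exactly $\mathsf X_\nu$. By Lemma 2.2 it is the only such system. Finally,
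$$\|\mathbf A_\nu-\mathbf A\|\le C(|s_\nu|+\epsilon_\nu)\le C\big(\operatorname{dist}(\kappa_\nu(\mathsf X_\nu),\mathsf Y)+\epsilon_\nu\big).$$
This proves statement 1 and the other half of (1.4). ∎

## 6 Schlesinger transformations and proof of Theorem 1.4

### 6.1 Convergence of the iterates

The exponents of a Bäcklund family have bounded imaginary parts. So every sequence $b_{\nu_i}(z_i)$ with $\nu_i\to\infty$ and $z_i\to z$ is admissible with $\phi=0$. By compactness, Lemma 3.1 holds uniformly for $z\in Z$ and large real $\nu$.

A trajectory that converges to an end eventually lies in a trapping region of that end, and such a region persists under small perturbations of constant type. The ends and homotopy classes of the trajectories are therefore locally constant in $(\nu,z)$, and hence constant. Thus $\kappa$ is independent of $n$ and $z$.

To prove (a), fix $z\in K$. For the disc $B$ about an even pole, $\oint_{\partial B}\omega_\nu$ is an affine function of $\nu$ that converges to $\oint_{\partial B}\omega$. It is therefore constant. By Proposition 4.1(a), $\tau_n=0$ in (5.3).

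Solving $S_n(s)=0$ as in Section 5.2, for one large $n$, gives a monodromy datum $\mathsf X$ with $\kappa(\mathsf X)=\mathsf Y$. It is unique by Proposition 4.1(b). Theorem 1.3, applied to the constant sequence $\mathsf X$, gives the existence of the iterates and the estimate at each point of $K$.

The estimate is uniform. Indeed, $t_0$ and the threshold for $n$ in Lemma 3.1 are uniform, and the chart $F$ depends holomorphically on $z$. The remaining constants in Section 5 depend only on locally uniform bounds for $\mathbf A(z)$, $b(z)$ and $F^{-1}$.

Part (b) follows from Proposition 5.1. A constant gauge transformation preserves the coincidence of two lines, whereas the monodromy datum of a limiting system is transversal.

### 6.2 Construction of Bäcklund families

We prove (c) one pole at a time. Place a pole that is to change at $0$, and let $d$ be its multiplicity. Put $\varsigma=0$ if it is even and $\varsigma=\frac12$ if it is odd. The polar part of $\omega$ is $\lambda^{\varsigma-d}p(\lambda)\,\mathrm d\lambda$, where $p$ is a polynomial with $p(0)\ne0$.

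Write the prescribed splitting as $d=d_0+d_1+\dots+d_r$. In the odd case, $d_0$ is the multiplicity of the new odd pole, or $0$ if there is none. Set
$$\omega_\nu=\frac{\lambda^{\varsigma-d_0}\,p(\lambda)\,\mathrm d\lambda}{\prod_{i=1}^r(\lambda-\varepsilon\alpha_i)^{d_i}},\qquad p(0)\,\varepsilon^{1+\varsigma-d}=\nu, \tag{6.1}$$
with distinct nonzero $\alpha_i$ to be chosen. Then $|\varepsilon|\asymp\nu^{-2/(k-2)}$, where $k$ is the order of this pole. The residue of $\omega_\nu$ at $\varepsilon\alpha_i$ is $\nu(R_i(\alpha)+\mathcal O(\varepsilon))$, where $R_i(\alpha)$ is the residue at $\alpha_i$ of
$$\widehat\omega=w^{\varsigma-d_0}\prod_{i=1}^r(w-\alpha_i)^{-d_i}\,\mathrm dw .$$

We claim that the algebraic map $R=(R_1,\dots,R_r)$ has invertible differential. Let $\dot\alpha$ be in its kernel. The corresponding variation of $\widehat\omega$ has no residues and is $\mathcal O(w^{\varsigma-d-1})\,\mathrm dw$ at infinity. It therefore equals $\mathrm d(w^\varsigma g)$, where $g$ is rational and $g=\mathcal O(w^{-d})$ at infinity.

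The function $g$ has poles of order at most $d_i$ at $\alpha_i$, and $g=\mathcal O(w^{1-d_0})$ at $0$. So $g\,w^{d_0-1}\prod(w-\alpha_i)^{d_i}$ is a polynomial that vanishes at infinity, and $g=0$. The variation is $\widehat\omega\sum d_i\dot\alpha_i/(w-\alpha_i)$, so $\dot\alpha=0$.

The image of $R$ thus contains a nonempty Zariski open set. In particular it contains an integer vector $v$ with nonzero entries and nonzero sum. Given any constants $\theta_i$, the implicit function theorem provides $\alpha=\alpha(\nu,z)$ for which the residues at the $\varepsilon\alpha_i$ are exactly $\theta_i+\nu v_i$. In the even case the sum of all residues of (6.1) equals the exponent of the original pole, so the residue at $0$ has the required form too. At Fuchsian poles we choose the sign of the exponent that has positive real part.

By the Chinese remainder theorem, the polar parts (6.1) at the different poles define a formal datum $b_\nu(z)$. It differs from $b(z)$ by $\mathcal O(\max|\varepsilon|)$. This proves (c). ∎

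*Proof of Corollary 1.5.* Every path in the diagram is a splitting of the kind allowed in (c). A system for which $q$ is defined is non-abelian, so (a) applies. Choose poles $a_n\to a$ and eigenvalues of $\mathbf A_n(a_n)$ that converge to the chosen eigenvalue of $\mathbf A(a)$. As $\mathbf A(a)\ne0$, the eigenvectors can be normalized to converge. The polynomials $\mathbf v_n\wedge\mathbf A_n(\lambda)\mathbf v_n$ then converge, and so do their second zeros. ∎

## 7 Rational solutions of Painlevé-III and proof of Theorem 1.1

We have $u_n(x;-m)=1/u_n(-x;m)$ by [4], and $W^+(\xi;m)=-W^-(\xi;-m)$ by uniqueness. It therefore suffices to treat the lower corner. Put
$$h=(2n)^{1/3},\qquad \mathrm ix=\tfrac n2+\tfrac h4\xi,\qquad \theta=m+\tfrac12 .$$

### 7.1 The confluence

We use the Riemann–Hilbert representation [4, Theorem 1] in the following form. For $x$ outside a discrete set, there is a system with double poles at $\lambda=0,\infty$ that is isomonodromic in $x$. Its leading coefficient at $\infty$ is diagonal, and its $(1,2)$ entry vanishes at $\lambda=\mathrm i/u_n(x;m)$. It has a sectionally analytic fundamental solution that behaves, up to invertible holomorphic or asymptotically constant left factors, like
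$$\mathrm e^{\mathrm ix\lambda\sigma_3/2}\lambda^{(n-m-1)\sigma_3/2}\ \text{ at }\infty,\qquad \mathrm e^{-\mathrm ix\sigma_3/(2\lambda)}\lambda^{(n+m)\sigma_3/2}\ \text{ at }0.$$
For $\mathrm ix>0$, its jump contour can be drawn as four arcs in the lower half-plane that meet at $-\mathrm i$:

- The arcs ending at $-\infty$ and $0^+$ carry upper triangular jumps. Their off-diagonal entries are nonzero multiples of $1/\Gamma(\frac12-m)$.
- The arcs ending at $+\infty$ and $0^-$ carry lower triangular jumps. Their off-diagonal entries are nonzero multiples of $1/\Gamma(\frac12+m)$.

Introduce $\zeta=h(1+\lambda)/(1-\lambda)$. This preserves the upper half-plane and sends $\lambda=0,\infty,-1$ to $\zeta=h,-h,0$. The polar parts of the system at $\zeta=\pm h$ are those of
$$\omega_n=\bigg[\frac{\zeta^2+\frac\xi2(1+\zeta^2/h^2)}{(1-\zeta^2/h^2)^2}-\frac1{2\zeta}\Big(\frac m{1-\zeta/h}+\frac{m+1}{1+\zeta/h}\Big)\bigg]\mathrm d\zeta. \tag{7.1}$$
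Indeed, the first term equals $\big[\frac{\mathrm ix}2(1+\lambda^{-2})+\frac n{2\lambda}\big]\mathrm d\lambda$, and the second has residues $\frac m2$ at $h$ and $\frac{m+1}2$ at $-h$.

Take $1/\zeta$ as the variable in (1.3), with $D_n=(\zeta^{-2}-h^{-2})^2$ and with $P_n$ read off from (7.1). For each parity of $n$ we obtain a Bäcklund family with $z=\xi$ and $\epsilon_n=\mathcal O(n^{-1/3})$. Its limit is
$$\omega=\Big(\zeta^2+\frac\xi2-\frac\theta\zeta\Big)\mathrm d\zeta .$$
The disc is $|\zeta|>R$, with marked points $R\mathrm e^{j\pi \mathrm i/3}$, $j=0,\dots,5$. An outer datum is simply six lines $L_0,\dots,L_5$.

### 7.2 The six lines

As in Section 6.1, the ends and homotopy classes of the trajectories do not change when $\xi$ and $m$ vary in a bounded set. So we may find them for $\xi=0$ and $m=-\frac12$. In that case $\omega_n/\mathrm d\zeta$ is positive on the real axis, which is therefore a union of trajectories. In particular, $\gamma_0$ runs along it to $h$, and $\gamma_3$ runs to $-h$.

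By Remark 3.3, each pole receives three consecutive trajectories, which end in alternating sectors. By the symmetry $\zeta\mapsto\bar\zeta$, those ending at $h$ are $\gamma_5,\gamma_0,\gamma_1$. No trajectory crosses the real axis. In terms of $\lambda$, this means:

- $\gamma_0,\gamma_1,\gamma_2,\gamma_3$ end at $0^-,0^+,+\infty,-\infty$, through the closed upper half-plane;
- $\gamma_4,\gamma_5$ end at $+\infty,0^+$, through the lower half-plane.

Let $\psi_1,\psi_2$ be the columns of the fundamental solution in the component that contains the upper half-plane. There $\psi_1$ is subdominant at $0^+$ and $-\infty$, and $\psi_2$ is subdominant at $0^-$ and $+\infty$. Starting from $\lambda=-1$, we reach the end of $\gamma_4$ by crossing the arc that ends at $-\infty$. We reach the end of $\gamma_5$ by crossing the arc that ends at $0^-$. Hence
$$L_0=L_2=[\psi_2],\quad L_1=L_3=[\psi_1],\quad L_4=[\psi_2+c'\psi_1],\quad L_5=[\psi_1+c\psi_2], \tag{7.2}$$
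where $c'$ and $c$ are nonzero multiples of $1/\Gamma(1-\theta)$ and $1/\Gamma(\theta)$ respectively.

This datum is transversal. Only $L_4\ne L_5$ is not evident, and it holds because these two lines belong to the same bigon as $L_1\neq L_2$. Applying the rule (2.1) to (7.2) and using Proposition 4.1(a), we find
$$1-cc'=\mathrm e^{2\pi \mathrm i\theta}. \tag{7.3}$$
Rescaling the basis multiplies $c$ and $c'$ by reciprocal numbers. So, up to conjugation, (7.2) is determined by (7.3) together with the following rule when $\theta\in\mathbb Z$:
$$c'=0\ne c\ \ \text{if }\theta\ge1,\qquad c=0\ne c'\ \ \text{if }\theta\le0. \tag{7.4}$$

### 7.3 Identification of the limit

Put $q=-W^-(\xi;m)$ and $w=q'-q^2-\xi/2$, and let $g\ne0$ satisfy $g'=-qg$. Away from the poles of $q$, the Jimbo–Miwa system [13]
$$\frac{\mathrm d\mathbf\Psi}{\mathrm d\zeta}=\begin{bmatrix}\zeta^2+w+\xi/2& g(\zeta-q)\\ -2(w\zeta+qw+\theta)/g&-\zeta^2-w-\xi/2\end{bmatrix}\mathbf\Psi \tag{7.5}$$
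is isomonodromic and non-abelian, and its formal datum is given by $\omega$.

Miller [18, Section 2] proved that, for $\theta\notin\mathbb Z$, this system has a fundamental solution that is asymptotic to $\zeta^{-\theta\sigma_3}\mathrm e^{(\zeta^3/3+\xi\zeta/2)\sigma_3}$ throughout the closed upper half-plane. To compare with his notation, take his spectral variable to be $-\mathrm i(2/3)^{1/3}\zeta$, put $y=-(3/2)^{1/3}\xi$ and $\mathrm ip=-\theta$, and conjugate by $\sigma_1$.

Thus $L_0=L_2$ and $L_1=L_3$ for (7.5). The tritronquée solution depends continuously on $m$, since its construction for large $\xi$ is locally uniform in $m$. So these equalities also hold for $\theta\in\mathbb Z$. The lines of (7.5) therefore have the form (7.2), and they satisfy (7.3).

Now let $\theta\in\mathbb Z$, so that $cc'=0$. If $c'=0$, one solution is subdominant in the sectors $0,2,4$, and its asymptotics hold in every direction. It is then $\mathrm e^{-\zeta^3/3-\xi\zeta/2}$ times a polynomial vector with leading term $\zeta^\theta(0,1)^{\mathsf T}$. This forces $\theta\ge0$. The value $\theta=0$ is excluded, because the $(1,2)$ entry of (7.5) does not vanish identically. In the same way, $c=0$ forces $\theta\le0$. Hence (7.4) holds for (7.5) too.

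So, for every $m$, the image under $\kappa$ of the monodromy datum of the rational solution is conjugate to the monodromy datum of (7.5). By Theorem 1.4(a) and Lemma 2.2, the Painlevé-III systems converge to (7.5), after constant gauge transformations, with error $\mathcal O(n^{-1/3})$. The convergence is uniform on compact sets that avoid the poles of $q$.

In both systems, the zero of the $(1,2)$ entry is the apparent singularity attached to the eigenvector of $-\omega_n$ at $\zeta=-h$, respectively of $-\omega$ at $\zeta=\infty$. These eigenvalues are simple. The image of $\lambda=\mathrm i/u_n$ therefore satisfies
$$q_n:=h\,\frac{u_n+\mathrm i}{u_n-\mathrm i}=q+\mathcal O(n^{-1/3}).$$
Solving for $u_n$ and using $h/2=(n/4)^{1/3}$, we obtain
$$\left(\tfrac n4\right)^{1/3}(1-\mathrm iu_n)=\frac{-q_n}{1-q_n/h}=W^-(\xi;m)+\mathcal O(n^{-1/3}).$$
The estimate is uniform, so it extends by continuity to the discrete set of $x$ excluded in Section 7.1. This proves Theorem 1.1. ∎
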